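# Logarithmically many Dehn twists suffice

Claude

*Autonomous unpublished manuscript*

**Abstract.** Groves proved that the modular group of a toral relatively hyperbolic group has finite index in its automorphism group. We prove a sharp quantitative form of this theorem. Up to a fixed finite set, every automorphism of norm $L$ is a product of $O(\log L)$ Dehn twists. The twists come from a fixed finite list of splittings, and the twisting elements have length polynomial in $L$. The logarithmic bound extends to torsion-free groups with arbitrary finitely generated parabolic subgroups. The proof also determines the exact cost of inverting an automorphism of a free group, answering two questions of Ladra, Silva and Ventura.

## 1. Introduction

Let $G\ne1$ have a finite generating set $S$ and word length $|\cdot|$. For $\varphi\in\operatorname{Aut}(G)$ put
$$\|\varphi\|=1+\max_{s\in S}|\varphi(s)|.$$
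This norm is submultiplicative and at least $2$. Implied constants never depend on $\varphi$.

A *twist* with *multiplier* $z$ is an automorphism $\tau_z$ of one of two kinds.

- $G=A*_CB$, the element $z\in A\cup B$ centralises $C$, and $\tau_z$ is the identity on $A$ and conjugation by $z$ on $B$.
- $G=A*_C$ with stable letter $t$, the element $z\in A$ centralises $C$, and $\tau_z$ is the identity on $A$ and sends $t$ to $tz$.

The twists of one fixed splitting form a *twist family*. Within a family, $\|\tau_z^{\pm1}\|=O(1+|z|)$. The inner automorphisms are the family of the splitting $1*_1G$. If $C$ is abelian, then $\tau_z$ is a Dehn twist over the abelian group $\langle C,z\rangle$, so it lies in the modular group $\operatorname{Mod}(G)$ of [Gr].

A group is *toral relatively hyperbolic* if it is torsion-free and hyperbolic relative to finitely many finitely generated abelian subgroups.

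### Previous results

Groves [Gr], extending Rips and Sela [RS], proved that $\operatorname{Mod}(\Gamma)$ has finite index in $\operatorname{Aut}(\Gamma)$ for toral relatively hyperbolic $\Gamma$. Guirardel and Levitt described the automorphisms of relatively one-ended groups with arbitrary parabolic subgroups by an exact sequence [GL1]. They also proved that $\operatorname{Out}(\Gamma)$ is of type VF in the toral case [GL2]. Fioravanti [Fi] recently proved virtual generation by twists and pseudo-twists for special groups. None of these results bounds the number of twists needed to write a given automorphism.

Logarithmic bounds are known for $\mathrm{GL}_n(\mathbb Z)$, by Euclid's algorithm, and for mapping class groups of punctured surfaces, by Dynnikov [Dy].

For a free group $F_r=\langle x_1,\dots,x_r\rangle$, put $\|\varphi\|_1=\sum|\varphi(x_j)|$. For an outer automorphism, take the minimum over representatives. Let $\alpha_r(n)$ and $\beta_r(n)$ be the maximum of $\|\varphi^{-1}\|_1$ subject to $\|\varphi\|_1\le n$, in $\operatorname{Aut}(F_r)$ and $\operatorname{Out}(F_r)$ respectively. Ladra, Silva and Ventura [LSV] settled rank $2$. For $r\geq3$ they proved
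$$n^r\lesssim\alpha_r(n),\qquad n^{r-1}\lesssim\beta_r(n)\lesssim n^{M_r}$$
with an unspecified $M_r$; see also [HM, AB]. They asked for the exact growth of both functions, and whether $\alpha_r$ is polynomially bounded.

### New results

**Theorem A.** *Let $\Gamma$ be a toral relatively hyperbolic group, possibly freely decomposable. There are finitely many twist families with abelian edge groups, a finite set $\mathcal F\subset\operatorname{Aut}(\Gamma)$ and a constant $K$ such that every $\varphi\in\operatorname{Aut}(\Gamma)$ can be written*
$$\varphi=\tau_1\cdots\tau_mf,\qquad f\in\mathcal F,\qquad m\le K\log\|\varphi\|, \tag{1}$$
*where each $\tau_j$ lies in one of these families and has a multiplier of length at most $\|\varphi\|^K$. Moreover $\|\varphi^{-1}\|\le\|\varphi\|^K$.*

The existence of the factorisations (1), without any bounds, already gives Groves's theorem. The logarithm cannot be improved in general (Section 7).

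Now let $G$ be torsion-free and hyperbolic relative to a finite family $\mathcal P$ of nontrivial finitely generated subgroups. Let $\operatorname{Aut}(G;\mathcal P)$ consist of the automorphisms sending each member of $\mathcal P$ to a conjugate. A splitting is *admissible* if its edge groups are cyclic (possibly trivial) or parabolic and all members of $\mathcal P$ are elliptic.

Suppose a maximal parabolic subgroup is a vertex group of an admissible splitting. An automorphism of this vertex group that agrees with an inner automorphism on each incident edge group extends to $G$ in the standard way [Le]. These extensions form a *parabolic family*. They are the analogue of Groves's generalised Dehn twists.

**Theorem B.** *For every such $(G,\mathcal P)$, there are finitely many twist families and parabolic families of admissible splittings, a finite set $\mathcal F$ and a constant $K$ such that every $\varphi\in\operatorname{Aut}(G;\mathcal P)$ has a factorisation (1) with all $\tau_j$ in these families.*

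**Theorem C.** *For every $r\ge3$,*
$$\alpha_r(n)\asymp n^{2r-1}\qquad\text{and}\qquad\beta_r(n)\asymp n^{2r-2}.$$

Applying Theorem C to powers gives $\lambda(\Phi^{-1})\le\lambda(\Phi)^{2r-2}$ for all $\Phi\in\operatorname{Out}(F_r)$, where $\lambda(\Phi)=\lim\|\Phi^n\|_1^{1/n}$. This makes explicit the Handel–Mosher comparison [HM] between the stretch factors of a fully irreducible automorphism and its inverse.

There are two main new tools, both for free products. One is a weighted count of spanning subgraphs that does not increase under Stallings folds [St2] (Lemma 3). The other is a move that deletes half of any edge of a labelled graph using a single twist (Lemma 5).

## 2. Conventions

We use Schreier rewriting in the following form.

**Lemma 1.** *Let $\mathcal N$ be a normal subgroup of finite index in $H$, with transversal $R\ni1$. Given $h=h_1\cdots h_m$, let $r_j\in R$ represent $h_1\cdots h_j$, with $r_0=1$. Then*
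$$h=(r_0h_1r_1^{-1})\cdots(r_{m-1}h_mr_m^{-1})\,r_m,$$
*and each bracket lies in $\mathcal N$. If $h_j\in\mathcal N$, its bracket is a conjugate of $h_j$ by an element of $R$. If $h_j$ ranges over a finite set, so does its bracket.* ∎

In Sections 3 and 4,
$$G=G_1*\cdots*G_p*F(x_1,\dots,x_k),$$
where the $G_i$ are arbitrary nontrivial finitely generated groups. The set $S$ consists of the $x_j$ and generators of the $G_i$. A *letter* is some $x_j^{\pm1}$ or a nontrivial element of some $G_i$. Each element of $G$ is a unique reduced word in letters.

Let $T$ be the Bass–Serre tree whose edges are the translates of $[o,x_jo]$ and $[o,v_i]$. Here $o$ has trivial stabiliser and $v_i$ has stabiliser $G_i$. The points of $Go$ on $[o,go]$ correspond to the prefixes of the reduced word for $g$. A vertex of a $G$-tree is *free* if its stabiliser is trivial.

An automorphism $\varphi$ is *pure* if it acts on each $G_i$ as conjugation by some $g_i\in G$. Its *size* is
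$$N(\varphi)=2+\sum_i|g_i|+\sum_j|\varphi(x_j)|,$$
minimised over the choices of $g_i$.

## 3. Inverting pure automorphisms

**Proposition 2.** *Every pure $\varphi$ satisfies $\|\varphi^{-1}\|=O(N(\varphi)^{2k+p+1})$. For free groups,*
$$\alpha_r(n)\le r\binom{2n}{2r-1},\qquad \beta_r(n)\le 2r^2\binom{2n}{2r-2}+r.$$

### 3.1. A monotone quantity

Let $Y$ be a $G$-tree with finite quotient, on whose unoriented edges $G$ acts freely. A *marking* is a nonempty invariant set $\Omega$ of vertices that contains all non-free vertices and meets every embedded cycle of $Y/G$. Let $\mu$ be an invariant pseudometric on $\Omega$.

Form $\widehat Y$ from $Y/G$ by identifying all marked vertices to one vertex $*$. Every embedded cycle $c$ of $\widehat Y$ passes through $*$. It lifts to a path in $Y$ with marked endpoints $y,y'$ and unmarked interior vertices. The lift is unique up to translation and reversal, because unmarked vertices are free. Put $w(c)=\mu(y,y')$, and define
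$$I(Y)=\sum_Uw(c_U).$$
Here $U$ ranges over the connected spanning subgraphs of $\widehat Y$ that contain exactly one cycle $c_U$. We call these subgraphs *unicyclic*.

**Lemma 3.** *Let $e=[v,u]$ and $e'=[v,u']$ be edges of $Y$ in different orbits. Assume that $u'$ is unmarked and is not in the orbit of $u$ or of $v$. Let $Y\to Y'$ be the fold identifying $ge$ with $ge'$ for all $g\in G$. Suppose that $\Omega$ maps bijectively to a marking of $Y'$, and give that marking the same pseudometric. Then $I(Y')\le I(Y)$.*

*Proof.* The graph $\widehat{Y'}$ is obtained from $\widehat Y$ by identifying the distinct vertices $u,u'$ and identifying $e,e'$ to one edge $e''$.

Let $U'\subset\widehat{Y'}$ be unicyclic, with cycle $c'$. Let $D$ be the spanning subgraph of $\widehat Y$ formed by the edges of $U'$ other than $e''$. All unicyclic subgraphs of $\widehat{Y'}$ have the same number of edges, so $D$ determines $U'$. It therefore suffices to find unicyclic subgraphs of $\widehat Y$, obtained by adding edges from $\{e,e'\}$ to $D$, with total weight at least $w(c')$.

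*Case 1: $e''\subset U'$.* Take $U=D\cup e\cup e'$. The fold $U\to U'$ is a homotopy equivalence, so $U$ is unicyclic. The loops $c_U$ and $c'$ generate the fundamental groups at $*$. Hence the image of $c_U$ reduces, as a based loop, to $c'$ or its inverse.

A cancellation can occur only where $c_U$ crosses the turn $\{e,e'\}$ at an interior vertex $v\ne*$. That vertex is free, so the same cancellation occurs in the lifted path. Thus the lifts of $c_U$ and $c'$ have corresponding endpoints, and $w(c_U)=w(c')$.

If $e''\not\subset U'$, then $D$ has one fewer edge than vertices and becomes connected when $u$ and $u'$ are identified. This leaves two cases.

*Case 2: $D$ has two components, containing $u$ and $u'$ respectively.* Then $D$ contains exactly one cycle. It maps onto $c'$ and has the same weight. Add whichever of $e,e'$ joins the two components.

*Case 3: $D$ is a spanning tree.* Both $D\cup e$ and $D\cup e'$ are unicyclic; call their cycles $c_1$ and $c_2$. The cycles $c_1,c_2,c'$ all contain $*$. So $*$ lies on each of the arcs $[v,u]$, $[v,u']$, $[u,u']$ of $D$.

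Starting from the vertices $u,u',v$ of $Y$, lift the arcs of $D$ leading to $*$. Let $y,y',y''$ be the marked endpoints of these lifts. Then
$$w(c')=\mu(y,y')\le\mu(y,y'')+\mu(y'',y')=w(c_1)+w(c_2).\qquad∎$$

### 3.2. A marked folding sequence

Let $\varphi$ be pure, and put $N=N(\varphi)$. Let $T_0$ be the tree $T$ with $g$ acting as $\varphi^{-1}(g)$. The trees $T_0$ and $T$ have the same elliptic subgroups.

Define an equivariant map $T_0\to T$ by $o\mapsto o$ and $v_i\mapsto g_iv_i$, sending edges to geodesics. Subdivide $T_0$ so that edges map to edges. It then has $E\le2N+p$ orbits of edges. If $p=0$, then $E=\|\varphi\|_1$.

If $T_t\to T$ is not injective, two edges $e=[v,u]$ and $e'=[v,u']$ have the same image. Fold them equivariantly to obtain $T_{t+1}$. We record three facts.

- The edges $e,e'$ lie in different orbits, because $G$ acts freely on the edges of $T$.
- The vertices $u,u'$ lie in different orbits. If $u'=gu$, then $g$ is elliptic in $T$, hence in $T_0$ and $T_t$. It therefore fixes the midpoint $v$ of $[u,gu]$, and $ge=e'$, which is impossible.
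- Distinct non-free vertices of $T_t$ have distinct images in $T$. Otherwise their stabilisers would generate an elliptic subgroup, whereas a nontrivial subgroup fixes at most one vertex of $T_t$.

After $M\le E$ folds we reach $T_M=T$. The non-free vertices of all the $T_t$ correspond bijectively, and so do the orbits of $o$.

Choose spanning trees $\Lambda_t\subset T_t/G$ by *backward* induction. Let $\Lambda_M$ consist of the images of the edges $[o,v_i]$, or the single vertex if $p=0$. If the folded edge lies in $\Lambda_{t+1}$, let $\Lambda_t$ be the preimage of $\Lambda_{t+1}$. Otherwise that preimage is a forest with two components, containing $u$ and $u'$ respectively. In that case add whichever of $e,e'$ joins them. In both cases, the $k$ edges outside $\Lambda_t$ map bijectively to the edges outside $\Lambda_{t+1}$.

Now subdivide each $T_t$ barycentrically. Mark the non-free vertices, the orbit of $o$, and the midpoints of the edges lying outside $\Lambda_t$. These markings correspond bijectively for all $t$.

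Each fold becomes two successive folds of half-edges. The marked vertices also meet every cycle of the intermediate quotient graph. Indeed, if $e,e'\subset\Lambda_t$, the first half-fold turns $\Lambda_t$ into another tree. Otherwise the merged midpoint is marked, and deleting all marked midpoints with their incident edges leaves a subgraph of the subdivided $\Lambda_t$.

So Lemma 3 applies to each half-fold, after interchanging $u$ and $u'$ if necessary. Let $\mu$ be the distance in $T_0$, with the edges *before any subdivision* having length $1$. We obtain $I(T)\le I(T_0)$.

Every cycle of $\widehat{T_0}$ has weight at most $k+p$, the total length of $T_0/G$. The graph $\widehat{T_0}$ has $2E$ edges. Its first Betti number is $2k+p$, because $k+p+1$ vertices were identified in a graph of rank $k$. A unicyclic subgraph thus omits $2k+p-1$ edges, and
$$I(T)\le(k+p)\binom{2E}{2k+p-1}. \tag{2}$$

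Every cycle of $\widehat T$ lies in a unicyclic subgraph, so its weight is at most $I(T)$. Also, for the marked points $o,go$ of $T$,
$$\mu(o,go)=d_T(o,\varphi^{-1}(g)o). \tag{3}$$

### 3.3. Proof of Proposition 2

**Free groups.** Let $p=0$ and $k=r$. Then $\widehat T$ is a rose whose $2r$ petals are the halves of the edges $[o,x_jo]$. By (3) and the triangle inequality, $\|\varphi^{-1}\|_1\le I(T)$. Now (2) gives the bound on $\alpha_r$.

For $\beta_r$, repeat the construction without marking the orbit of $o$. The Betti number drops by one, so $I:=I(T)\le r\binom{2E}{2r-2}$. Any two marked points adjacent to $o$ are at $\mu$-distance at most $I$. Fix one of them, $y$. Passing through the midpoint of $[o,x_jo]$ gives $\mu(y,x_jy)\le2I$. So some point of the Cayley tree is moved at most $2I$ by every $\varphi^{-1}(x_j)$. A nearest vertex is moved at most $2I+1$, which gives the bound on $\beta_r$.

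**General case.** For $s\in S$, the segment $[o,so]$ is a union of two lifts of cycles of $\widehat T$. By (2) and (3), $\varphi^{-1}(s)$ has $O(N^{2k+p-1})$ letters. It remains to show that each letter has word length $O(N^2)$. For this we forget the barycentric subdivision.

For $a,a'\in G_i$, define the *angle* between the edges $g[v_i,ao]$ and $g[v_i,a'o]$ of $T$ to be $|a^{-1}a'|$. This is an invariant metric on the edges at each non-free vertex. If a free vertex of $T_t$ maps to a non-free vertex of $T$, its *spread* is the diameter of the set of images of its edges.

In $T_0$ the spreads are word lengths of letters of the $g_i$ and $\varphi(x_j)$, and their sum over orbits is at most $N$. When two free vertices merge, their sets of images overlap, so the new spread is at most the sum of the old ones. Hence every spread in every $T_t$ is at most $N$.

Fix a non-free vertex $y$ and an element $g\in G$. Let $d_t(y,g)$ be the image in $T$ of the first edge of the geodesic from $y$ to $go$ in $T_t$. Under a fold, a geodesic is tightened by deleting its subpaths that are translates of $[u,u']$. So $d_t(y,g)$ changes only if the geodesic begins with such a subpath, say from $y=u$ to $u'$.

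In that case $u'$ is free, so the next edge of the geodesic is not deleted. That edge and $e'$ both meet $u'$, and $e,e'$ have the same image. Thus $d_t(y,g)$ changes by an angle of at most $N$.

The angle between $d_M(y,1)$ and $d_M(y,s)$ is at most $1$. So the angle between $d_0(y,1)$ and $d_0(y,s)$ is at most $1+2MN$.

Finally, $T_0\to T$ sends the direction $[v_i,ao]$ to $g_i[v_i,ac_io]$, for a fixed $c_i\in G_i$ with $|c_i|\le|g_i|$. It therefore changes angles by at most $2N$. The word lengths of the $G_i$-letters of $\varphi^{-1}(s)$ are the angles along $[o,\varphi^{-1}(s)o]$. They are thus at most $1+2MN+2N=O(N^2)$. ∎

## 4. Factorising pure automorphisms

A pure automorphism is *formal* if it preserves $F_k=\langle x_1,\dots,x_k\rangle$ and the $g_i$ can be chosen in $F_k$. By Nielsen's theorem, the formal automorphisms are generated by twists over the trivial group together with, if $k\geq1$, the inversion of $x_1$.

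**Proposition 4.** *Every pure $\varphi$ of size $N$ is a product of $O(\log N)$ factors. Each factor either belongs to a fixed finite set of formal automorphisms, or is a twist with multiplier of length $N^{O(1)}$. The twists come from finitely many splittings over the trivial group, in which all $G_i$ are elliptic.*

### 4.1. Labelled graphs

Consider a finite connected graph $X$ with distinguished vertices $s_0,\dots,s_p$, not necessarily distinct. Each oriented edge $e$ has a label $\lambda(e)\in G$, with $\lambda(\bar e)=\lambda(e)^{-1}$. A *path* is a sequence of steps. A step either crosses an edge or, at $s_i$ with $i\ge1$, reads an element of $G_i$. The label of a path is the product of the labels of its steps.

Let $\pi(X)$ be the fundamental group, based at $s_0$, of $X$ with a $K(G_i,1)$ attached at each $s_i$, $i\geq 1$. We call $X$ a *labelled graph* if $\lambda\colon\pi(X)\to G$ is an isomorphism. Killing the $G_i$ then gives an isomorphism
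$$\pi_1(X)\longrightarrow F_k. \tag{4}$$
Let $\ell(X)$ be the total number of letters in the edge labels, and let $W(X)$ be their total word length.

To *tighten* $X$, repeat the following operations as long as possible:

- collapse an edge with trivial label (it is not a loop, since $\lambda$ is injective);
- delete an undistinguished vertex of valence $1$, with its edge;
- erase an undistinguished vertex of valence $2$, multiplying the two labels.

This increases neither $\ell$ nor $W$. By an Euler characteristic count, a tight graph has at most $B=3(k+p)$ edges.

We subdivide edges only between letters of their reduced labels. An oriented edge $e$ is *removable* if there is a path $\gamma$ that starts at the origin of $e$, does not cross $e$, and has label $\lambda(e)$. To *remove* $e$, slide its origin along $\gamma$, so that its label becomes trivial.

A path started at a point of $Go$ has a *trace* in $T$: a step with label $h$ taken from $go$ traces $[go,gho]$.

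**Lemma 5 (halving).** *Let $X$ be tight. Subdivide an edge as $e=e_1e_2$, with both labels nontrivial. After at most one further subdivision, $e_1$ or $\bar e_2$ is removable.*

*Proof.* Suppose not. The loops avoiding $e$ form a proper subgroup of $\pi(X)$. This is clear if $e$ is nonseparating. If $e$ separates, tightness implies that the side not containing $s_0$ contains a cycle or some $s_i$.

So some letter $a$ is not the label of a loop avoiding $e$. Choose a loop at $s_0$ with label $a$,
$$\gamma_0\varepsilon_1\gamma_1\cdots\varepsilon_n\gamma_n,\qquad\varepsilon_i\in\{e,\bar e\},$$
where the $\gamma_i$ avoid $e$ and $n\ge1$ is minimal. Trace it from $o$.

Let $Z_i\subset T$ be the subtree traced by all paths that avoid $e$ and start where $\gamma_i$ starts. Let $q_i\in Go$ be the point traced at the subdivision point of $\varepsilon_i$. Since neither part of $e$ is removable, $q_i\notin Z_{i-1}\cup Z_i$. The trace of $\varepsilon_i$ is a geodesic from $Z_{i-1}$ through $q_i$ to $Z_i$. Hence $q_i$ separates $Z_{i-1}$ from $Z_i$.

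We claim that $q_{i+1}$ lies in the same component of $T\setminus\{q_i\}$ as $Z_i$. Otherwise $q_i$ lies on the geodesic from $Z_i$ to $q_{i+1}$, and hence on the trace of the first part of $\varepsilon_{i+1}$. There are two possibilities.

- If $\varepsilon_{i+1}=\varepsilon_i$, follow $\gamma_i$ and then the first part of $\varepsilon_{i+1}$ until the trace reaches $q_i$. This path avoids the second part of $\varepsilon_i$ and shows that its reverse is removable, contrary to assumption.
- If $\varepsilon_{i+1}=\bar\varepsilon_i$, then $\gamma_i$ is a loop, and its label is nontrivial by minimality of $n$. A conjugate $g\neq1$ of this label preserves $Z_i$ and sends $q_i$ to $q_{i+1}$. The two points are then equally far from $Z_i$, which forces $q_i=q_{i+1}$. This is impossible because $q_i$ is free.

This proves the claim. Symmetrically, $q_{i-1}$ lies on the same side of $q_i$ as $Z_{i-1}$. Therefore $o,q_1,\dots,q_n,ao$ are distinct and lie in this order on a geodesic. But $a$ is a letter, so $[o,ao]$ has no interior point in $Go$, a contradiction. ∎

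The next lemma is Stallings's binding-tie argument [St1].

**Lemma 6.** *If every edge label of $X$ is a letter and $X$ has at least two vertices, then some edge is removable.*

*Proof.* Since $\lambda$ is onto, some path with distinct endpoints has trivial label. Choose one with the fewest steps. No proper nonempty subpath has trivial label. So its trace is closed and repeats no point of $Go$ except its endpoint. As $T$ is a tree, either the path consists of two edges labelled $x_j^{\pm1},x_j^{\mp1}$, or all its labels lie in one $G_i$.

In the first case the two edges are different. In the second case, the edges labelled in $G_i$ form a forest, by (4). Keeping its label and endpoints, we can then replace the path by an embedded arc or by $\alpha g\beta$, where $g\in G_i$ and $\alpha,\beta$ are arcs of the forest to and from $s_i$. Since the endpoints differ, the first or the last edge is crossed only once.

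In both cases, after reversing the path if necessary, its first step is an edge $e$ that it crosses only once. The rest of the path shows that $\bar e$ is removable. ∎

### 4.2. Proof of Proposition 4

Start with $k$ loops at $s_0$ labelled $\varphi(x_j)$ and $p$ edges from $s_0$ to $s_i$ labelled $g_i$. Tighten this graph.

If some label has at least two letters, divide a label with the most letters as evenly as possible and apply Lemma 5. Otherwise, if there are at least two vertices, apply Lemma 6. Remove the resulting edge, tighten, and repeat.

Each round multiplies $\ell$ by at most $1-\frac1{3B}$, so there are $O(\log N)$ rounds. Throughout, $W\le N$, and all graphs have bounded size. The process ends with one vertex and $k$ loops labelled by letters. By (4), these labels are the $x_j$, up to order and inversion.

For each of the finitely many underlying graphs $X$ with distinguished vertices, fix a spanning tree and an ordering and orientation of the other edges. This gives an isomorphism $\theta_X\colon G\to\pi(X)$. For each labelled graph in the process, $\psi_X=\lambda\theta_X$ is pure of size $O(N)$. For the initial graph, with the obvious choice, $\psi_X=\varphi$. For the final graph, $\psi_X$ permutes and inverts the $x_j$.

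A subdivision or tightening step changes $\psi_X$ by precomposition with one of finitely many formal automorphisms.

Consider a removal of $e$ along $\gamma$. Let $\delta$ be an embedded edge path avoiding $e$, with the same endpoints as $\gamma$. The slide along $\gamma$ is the composite of the automorphism $e\mapsto\delta\gamma^{-1}e$ of $\pi(X)$ and the slide along $\delta$. The slide along $\delta$ contributes one of finitely many formal automorphisms.

Under $\theta_X$, the automorphism $e\mapsto\delta\gamma^{-1}e$ is a twist of the splitting dual to $e$. There are finitely many such splittings. The multiplier $z$ satisfies
$$\theta_X(z)^{\pm1}=\kappa\delta\gamma^{-1}\kappa^{-1},$$
where $\kappa$ is a fixed embedded path from $s_0$ to the origin of $e$. Since $\lambda(\gamma)=\lambda(e)$, we have $|\psi_X(z)|\le4N$. By Proposition 2,
$$|z|\le4N\|\psi_X^{-1}\|=N^{O(1)}.$$
Each round contributes boundedly many factors, which completes the proof. ∎

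## 5. Surfaces and matrices

The *cost* of a product $b_1^{n_1}\cdots b_m^{n_m}$, with all $n_j\ne0$, is $\sum_j\log(2|n_j|)$.

Let $\Sigma$ be a compact hyperbolic surface with geodesic boundary, possibly closed or non-orientable. Let $\operatorname{MCG}(\Sigma)$ be its group of homeomorphisms up to isotopy, where the boundary need not be fixed. Dehn twists generate a normal subgroup $\mathcal D(\Sigma)$ of finite index; this is due to Dehn and Lickorish, and to Korkmaz [Ko] for punctured non-orientable surfaces. Write $\operatorname{len}$ for geodesic length.

The next lemma is essentially Dynnikov's theorem [Dy]. We include a proof that covers all the surfaces we need. The acceleration and the counting follow ideas of [AHT] and [EN].

**Lemma 7.** *There are a finite set $\mathcal C$ of non-peripheral simple closed geodesics and a finite set of Dehn twists such that every $\Phi\in\mathcal D(\Sigma)$ is a product of powers of these twists of cost $O(\log L)$, where $L=2+\sum_{\gamma\in\mathcal C}\operatorname{len}(\Phi\gamma)$.*

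*Proof.* By Lemma 1, we may also use factors from any fixed finite subset of $\operatorname{MCG}(\Sigma)$, with exponent $1$.

Fix disjoint simple closed geodesics, possibly one-sided, that cut $\Sigma$ into pairs of pants. Call their union $Q$. Let $\mathcal C$ consist of these curves and, for each two-sided $c\subset Q$, a simple closed geodesic $\gamma_c$ crossing $c$.

*Diagrams.* A *diagram* is an embedded ribbon graph, together with some circles disjoint from it. At each vertex the half-edges are divided into two linearly ordered sides, as at a switch of a train track. Positive integer weights on the edges, with equal sums on the two sides of each vertex, determine a multicurve. The circles are also components of this multicurve.

Fix a generic geodesic triangulation of $\Sigma$. The normal arcs of the geodesic multicurve $\Phi(Q)$ give a weighted diagram for it. This diagram belongs to a fixed finite set and has at most $B'$ edges, for a constant $B'$. Its weights are at most some $W'$ with $2\leq W'=O(L)$.

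Choose a vertex and one of its two ends. Let $a,b$ be the outermost half-edges at that end, one on each side. Perform one of three moves.

1. If their weights differ, say $w(a)>w(b)$, slide $b$ along the outer side of the edge of $a$, and subtract $w(b)$ from $w(a)$. Call $a$ the *winner*. It remains outermost.
2. If they belong to different edges of equal weight, detach them and join them into one edge.
3. If they belong to the same edge, detach it to form a circle. Its weight is $1$, because no two components of $\Phi(Q)$ are parallel and none bounds a Möbius band.

Delete any vertex that has no edges left. Each move preserves the multicurve.

Keep working at the same end of the same vertex until move 2 or 3 occurs, and call this a *phase*. Each phase lowers the number of edges. After at most $B'$ phases only circles remain, and they form $\Phi(Q)$.

*Counting within a phase.* Divide the moves of type 1 into maximal *runs* with the same winner. Let $a$ be the winner of a run, and let $a'$ be the other end of its edge.

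Suppose that $a'$ lies on the opposite side of the same vertex, and that this edge is a two-sided loop. Then the run cyclically permutes the half-edges between $a'$ and the chosen end. Each full cycle applies a Dehn twist about the loop. In every other situation a half-edge loses at most once during the run. So the $j$th run consists of $q_j\ge0$ applications of one Dehn twist and at most $2B'$ further moves.

Let the weight of the winner fall from $w_j$ to $w_j'$ in this run. If $q_j>0$, let $\sigma$ be the total weight of the cycled half-edges. Then $w_j\ge q_j\sigma+w_j'$, and $w_j'\le\sigma$ because the run has ended. So in all cases
$$w_j/w_j'\ge q_j+1.$$
For $j\ge2$, the first loser in run $j$ is the previous winner. Hence
$$w_j\ge w_j'+w_{j-1}'\ge2\sqrt{w_j'w_{j-1}'}.$$
The product of all the weights falls by the factor $w_j/w_j'$ in run $j$, so $\prod_jw_j/w_j'\le W'^{B'}$. If there are $m$ runs, the two inequalities give
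$$\prod_j(q_j+1)\le W'^{B'},\qquad 2^{m-1}\le W'^{B'+1/2}.$$

*The factorisation.* Up to $\operatorname{MCG}(\Sigma)$ there are finitely many unweighted diagrams of bounded size. Choose representatives $\Delta_i$. A single move turns $g\Delta_i$ into $gb\Delta_{i'}$, with $b$ in a fixed finite set. A block of $q$ full cycles turns $g\Delta_i$ into $gD^q\Delta_i$, with $D$ in a fixed finite set of Dehn twists. Thus $\Phi(Q)=g(Q)$ for a product $g$ of cost $O(\log L)$.

The twists $D_c$ about the two-sided curves of $Q$ generate a finite-index subgroup of the stabiliser of $Q$. After appending one more factor to $g$, we therefore have $g^{-1}\Phi=\prod_cD_c^{n_c}$.

A power $D^n$ of a fixed twist has an $O(|n|)$-Lipschitz representative. So $g^{-1}$ has an $L^{O(1)}$-Lipschitz representative, and $\operatorname{len}(g^{-1}\Phi\gamma_c)=L^{O(1)}$.

A multitwist $D=\prod D_c^{n_c}$ and a simple closed curve $\gamma$ on an orientable surface satisfy
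$$i(D\gamma,\gamma)\ge\sum_c(|n_c|-2)\,i(c,\gamma)^2$$
by [Iv, Lemma 4.2]. Apply this to each $\gamma_c$, lifting to the orientation cover if necessary. Intersection number with a fixed curve is at most a constant times length. Hence $|n_c|=L^{O(1)}$, and the multitwist also has cost $O(\log L)$. ∎

**Lemma 8.** *Fix a basis of $\mathbb Z^d$ and a subset $J$ of it. Let a matrix of determinant $1$ fix $J$ pointwise and have entries bounded by $L\geq2$. Then it is a product, of cost $O(\log L)$, of powers of elementary matrices fixing $J$.*

*Proof.* Euclid's algorithm on integers bounded by $L$ takes $O(\log L)$ steps, and the product of its nonzero quotients is at most $L$. So one column of the block complementary to $J$ can be cleared at cost $O(\log L)$. The entries are then $L^{O(1)}$. Repeat for the other columns of this block. Boundedly many further elementary powers, with exponents $L^{O(1)}$, clear the remaining off-diagonal entries. What is left is one of finitely many diagonal matrices of determinant $1$, each a fixed product of elementary matrices fixing $J$. ∎

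## 6. The freely indecomposable case

In the toral case we take $\mathcal P$ to be a set of representatives of the conjugacy classes of noncyclic maximal abelian subgroups. Then $\operatorname{Aut}(\Gamma;\mathcal P)$ has finite index in $\operatorname{Aut}(\Gamma)$.

**Lemma 9.** *Let $g,g'$ be fixed noncommuting elements of a toral relatively hyperbolic group $\Gamma$. Then for all $x\in\Gamma$,*
$$|x|=O(|x^{-1}gx|+|x^{-1}g'x|).$$

*Proof.* A maximal cyclic non-parabolic subgroup may be added to the peripheral structure [Os2, Corollary 1.7]. So we may assume that $g$ and $g'$ stabilise peripheral cosets $R$ and $R'$. These cosets are distinct, because $g$ and $g'$ do not commute.

By [Si, Section 2], there is a constant $K_0$ for which closest-point projections have the following two properties, and likewise with $R,R'$ interchanged.

- If $d(\pi_Rx,\pi_Ry)\ge K_0$, then $d(x,y)\ge d(x,R)-K_0$.
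- The set $\pi_R(R')$ has diameter at most $K_0$.

Peripheral subgroups are abelian, so $g^n$ moves all points of $R$ by the same distance. Fix $n$ so that this distance is large. The first property gives
$$d(x,R)\le d(x,g^nx)+K_0\le n|x^{-1}gx|+K_0.$$
The same argument bounds $d(x,R')$.

Put $y=\pi_{R'}x$. By the second property, $\pi_Ry$ lies in a fixed bounded set. Finally,
$$d(x,\pi_Ry)\le d(x,y)+d(y,R)\le2d(x,R')+d(x,R).\qquad∎$$

**Proposition 10.** *Theorems A and B hold when $G$ is freely indecomposable relative to $\mathcal P$.*

*Proof.* If $G$ is cyclic or belongs to $\mathcal P$, Theorem B is trivial. Theorem A then follows from Lemma 8, since elementary matrices are twists of HNN splittings of $\mathbb Z^d$. Assume from now on that $G$ is neither.

We use the following theorem of Guirardel and Levitt [GL1, Section 3.3 and Theorem 4.3], stated for torsion-free groups. "Elementary" means cyclic or parabolic.

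> There is an $\operatorname{Aut}(G;\mathcal P)$-invariant admissible tree $T_{\rm can}$ with finite quotient and nontrivial edge groups. Each edge joins a vertex with maximal elementary stabiliser to a vertex with non-elementary stabiliser. Some non-elementary vertices $v$ are *surface vertices*: $G_v=\pi_1\Sigma_v$, and the incident edge groups and parabolic subgroups of $G_v$ lie in boundary subgroups. A finite-index subgroup $\operatorname{Out}^1$ of $\operatorname{Out}(G;\mathcal P)$ fits into an exact sequence
> $$1\to\mathcal T\to\operatorname{Out}^1\xrightarrow{\ \rho\ }\prod_vM_v\times\prod_wO_w\to1.$$
> The map $\rho$ is restriction to the surface vertices $v$ and the parabolic vertices $w$. The group $M_v$ has finite index in $\operatorname{MCG}(\Sigma_v)$. The group $O_w\le\operatorname{Out}(G_w)$ consists of the classes that act by conjugation on each incident edge group.

The kernel $\mathcal T$ is the group of twists of $T_{\rm can}$. It is the image of the direct product, over oriented edges $e$ of the quotient graph, of the centralisers of $G_e$ in the group at the origin of $e$. Two kinds of relations hold in $\mathcal T$ [Le]. A central element of $G_e$, used at both ends of $e$, gives the identity. So does a central element of a vertex group, used on all edges at that vertex.

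**Step 1: a convenient finite-index subgroup.** For Theorem B put $E_w=O_w$. For Theorem A let $E_w$ be the determinant-one subgroup of $O_w$.

In the toral case, choose a basis of $G_w$ extending a basis $J$ of the smallest direct summand that contains the incident edge groups. Then $E_w$ is the group of Lemma 8. Each elementary matrix $b\mapsto b+b'$, with $b\notin J$, extends to a twist of $G$. Its stable letter is $b$, and its edge group is spanned by the other basis elements.

Let $H\le\operatorname{Out}(G;\mathcal P)$ be generated by $\mathcal T$, the Dehn twists about curves in the surfaces $\Sigma_v$, and the extensions of elements of the $E_w$. Restriction $\rho$ is defined on $H$, and
$$\rho(H)=\prod_v\mathcal D(\Sigma_v)\times\prod_wE_w.$$
The subgroup $H\cap\operatorname{Out}^1$ has finite index in $H$ and contains $\mathcal T$. By the exact sequence, $H$ has finite index in $\operatorname{Out}(G;\mathcal P)$, and $\mathcal T$ has finite index in $\ker(\rho|_H)$.

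Multiplying on the right by an element of a fixed finite set, we may assume that the class of $\varphi$ lies in $H$. Write $\Phi_v,\Phi_w$ for its restrictions.

**Step 2: the surface restrictions are short.** Let $\gamma$ be a fixed non-peripheral simple closed geodesic in $\Sigma_v$. We claim that
$$\operatorname{len}(\Phi_v\gamma)=O(\|\varphi\|). \tag{5}$$
This is clear if $G=G_v$. Otherwise fix an elementary vertex $w_0$ of $T_{\rm can}$. For $h\in G$, the stabiliser of the first edge of $[v,hw_0]$ preserves a unique boundary line $b(h)$ of the universal cover $\widetilde\Sigma_v$. The map $b$ is $G_v$-equivariant.

Let $s\in S$. If the first edges for $h$ and $hs$ differ, they are consecutive edges of $h[w_0,sw_0]$. Such pairs lie in finitely many $G_v$-orbits. Hence the distance between $b(h)$ and $b(hs)$ is uniformly bounded.

Let $g=h\varphi(\gamma)h^{-1}\in G_v$ represent $\Phi_v\gamma$. Its axis covers a non-peripheral simple closed geodesic. By the collar lemma, the axis stays a uniform positive distance from all boundary lines. So boundary lines have projections of uniformly bounded diameter to this axis.

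In the Cayley graph, $h$ is joined to $g^nh=h\varphi(\gamma)^n$ by a path of length at most $n|\varphi(\gamma)|$. Apply $b$ along this path and project to the axis. This gives $n\operatorname{len}(\Phi_v\gamma)=O(n|\varphi(\gamma)|+1)$, which proves (5).

**Step 3: the factorisation.** By (5) and Lemma 7, each $\Phi_v$ is a product of powers of finitely many fixed Dehn twists, of cost $O(\log\|\varphi\|)$. Lift these Dehn twists to fixed twists of $G$.

For Theorem B, lift each $\Phi_w$ to one member of a parabolic family.

For Theorem A, recall that parabolic subgroups are undistorted [Os1]. For $a\in G_w$, the element $\Phi_w(a)$ is conjugate to $\varphi(a)$. Comparing stable word lengths shows that the matrix $\Phi_w$ has entries $O(\|\varphi\|)$. Apply Lemma 8 and lift the elementary matrices to twists.

Let $\psi$ be the product of all these lifts. It has $O(\log\|\varphi\|)$ factors, and $\rho(\psi)=\rho(\varphi)$. So
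$$\varphi=\psi\chi f,$$
where $f$ lies in a fixed finite set and the class of $\chi$ lies in $\mathcal T$. The automorphism $\chi$ is a product of an inner automorphism and one twist for each oriented edge. This proves Theorem B.

**Step 4: sizes in the toral case.** The cost bound shows that the multipliers in $\psi$, and both norms $\|\psi^{\pm1}\|$, are $\|\varphi\|^{O(1)}$. Hence $\|\chi\|=\|\varphi\|^{O(1)}$.

Let $e$ join a nonabelian vertex $v$ to an abelian vertex $w$. Maximal abelian subgroups are malnormal, so the centraliser of $G_e$ in $G_v$ is $G_v\cap G_w=G_e$. By the relations in $\mathcal T$, we may therefore write the class of $\chi$ using only multipliers $z_e\in G_w$ at the abelian ends of edges. We may also assume that $z_{e_0}=1$ for one chosen edge $e_0$ at each $w$.

Fix a lift of $w$ and incident lifts $[w,v_e]$ of the edges at $w$. There is then a single $h\in G$ such that $\chi$ acts on each $G_{v_e}$ as conjugation by $hz_e$. These groups are nonabelian, so Lemma 9 gives $|hz_e|=O(\|\chi\|)$. Comparing $e$ with $e_0$ gives $|z_e|=O(\|\chi\|)$.

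The remaining inner automorphism now has polynomially bounded norm. By Lemma 9, its multiplier has polynomially bounded length. Thus $\chi$ is a product of boundedly many twists with multipliers of length $\|\varphi\|^{O(1)}$. This also bounds $\|\chi^{-1}\|$, and hence $\|\varphi^{-1}\|$. ∎

## 7. Proof of Theorems A and B

Take a Grushko decomposition $G=G_1*\cdots*G_p*F_k$ relative to $\mathcal P$. Each $G_i$ is hyperbolic relative to an induced family $\mathcal P_i$, and is freely indecomposable relative to it. In the toral case each $G_i$ is toral. Changing $S$ changes norms by a bounded factor, so we take $S$ as in Section 2.

Automorphisms preserving $\mathcal P$ permute the conjugacy classes of the $G_i$. After multiplying by an element of a fixed finite set, we may assume that
$$\varphi(a)=g_i\varphi_i(a)g_i^{-1}\quad(a\in G_i),\qquad\varphi_i\in\operatorname{Aut}(G_i;\mathcal P_i).$$
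Choose $g_i$ so that it does not end in a letter of $G_i$. The displayed word is then reduced, so $|g_i|\le\|\varphi\|$ and $\|\varphi_i\|\le\|\varphi\|$.

Put $\theta=\varphi_1*\cdots*\varphi_p*\mathrm{id}$. Then $\varphi\theta^{-1}$ is pure, with conjugators $g_i$, and it sends $x_j$ to $\varphi(x_j)$. So it has size $O(\|\varphi\|)$.

Apply Proposition 4 to $\varphi\theta^{-1}$ and Proposition 10 to each $\varphi_i$. Twist families and parabolic families of $G_i$ extend to such families of $G$, by attaching the other free factors along an edge with trivial group. We obtain a factorisation of $\varphi$ with $O(\log\|\varphi\|)$ factors. Each factor lies in a fixed finite set or in one of finitely many families of the required kind.

In the toral case all multipliers have length $\|\varphi\|^{O(1)}$. Propositions 2 and 10 also give
$$\|\varphi^{-1}\|\le\|\theta^{-1}\|\,\|(\varphi\theta^{-1})^{-1}\|=\|\varphi\|^{O(1)}.$$

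It remains to move the factors from the finite set to the end. Let $\mathcal N$ be the subgroup generated by all families of the required kind. It is normal in $\operatorname{Aut}(\Gamma)$ for Theorem A, and in $\operatorname{Aut}(G;\mathcal P)$ for Theorem B.

Modulo $\mathcal N$, each $\operatorname{Aut}(G_i;\mathcal P_i)$ has finite image, by Proposition 10. The pure automorphisms have image of order at most $2$, by Proposition 4 and the description of formal automorphisms. The decomposition $\varphi=(\varphi\theta^{-1})\theta$ therefore shows that $\mathcal N$ has finite index.

Now apply Lemma 1. It replaces each family by finitely many conjugate families, and changes the lengths of multipliers by a bounded factor. The other brackets belong to a finite subset of $\mathcal N$. Write each element of that subset once and for all as a product of members of families, and add these families to the list. This gives (1). ∎

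**The logarithm is optimal.** Let $\Gamma$ be the fundamental group of a closed orientable surface of genus at least $2$. A twist family with trivial edge group consists of inner automorphisms. A family with nontrivial edge group fixes a nontrivial conjugacy class. Its image in the mapping class group is therefore finite or preserves a multicurve, so it has bounded orbits in the curve graph.

Hence, for any finite list of families and any finite $\mathcal F$, a product $\tau_1\cdots\tau_mf$ moves a base vertex of the curve graph by $O(m+1)$. If $\varphi$ is pseudo-Anosov, then $\varphi^n$ moves it by at least $cn$ for some $c>0$ [MM]. On the other hand, $\log\|\varphi^n\|\le n\log\|\varphi\|$. So the bound on $m$ cannot be replaced by $o(\log\|\varphi\|)$, even if the multipliers are unrestricted.

## 8. Proof of Theorem C

The upper bounds are in Proposition 2. For the lower bounds, let $r\ge3$ and $n\ge1$, and let $y_1,\dots,y_r$ be a basis of $F_r$. Define
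$$b_1=y_1,\qquad b_i=y_ib_{i-1}^n\quad(2\le i\le r).$$
Put $a_1=y_1$ and $w_2=y_1^nb_r^{-n}$. For $2\le i\le r$, define successively
$$a_i=w_ib_iw_i^{-1},\qquad w_{i+1}=(a_ia_1^{-1})^n.$$

**The $y_i$ are short words in the $a_i$.** For $i\ge3$, the element $w_i$ is a word of length $2n$ in the $a_j$, and $b_i=w_i^{-1}a_iw_i$. Since $r\ge3$, the element
$$w_2=a_1^nw_r^{-1}a_r^{-n}w_r$$
is a word of length at most $6n$ in the $a_j$. So every power $b_i^t$ has length at most $12n+|t|$. Hence $y_1=a_1$ and $y_i=b_ib_{i-1}^{-n}$ all have length at most $26n$. In particular the $a_i$ generate $F_r$, so they form a basis.

**The $a_i$ are long words in the $y_i$.** The word $b_i$ is positive, begins with $y_i$ and ends with $y_1$. The word $b_r$ ends with $y_2y_1^n$ and has length at least $n^{r-1}+1$. So the reduced form of $w_2$ begins with $y_2^{-1}$, ends with $y_r^{-1}$, and has length at least $n^r$.

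Since $r\ne2$, there is no cancellation in $a_2=w_2b_2w_2^{-1}$. Inductively, for $2\le i\le r$, the word $a_i$ begins with $y_2^{-1}$ and ends with $y_2$. The word $w_{i+1}$ then begins with $y_2^{-1}$ and ends with $y_1^{-1}$, and no cancellation occurs in any subsequent defining product. Therefore
$$|a_r|_y\ge n^{2r-2},\qquad|w_{r+1}|_y\ge n^{2r-1},$$
and $a_ra_1^{-1}$ is cyclically reduced as a word in the $y_i$.

**Conclusion.** Measure norms in the basis $(a_i)$, and define $\varphi(a_i)=y_i$. Then $\|\varphi\|_1\le26rn$, and $|\varphi^{-1}(g)|_a=|g|_y$ for every $g$. So every representative of the outer class of $\varphi^{-1}$ sends $a_ra_1^{-1}$ to an element of length at least $n^{2r-2}$. Thus
$$\beta_r(26rn)\ge n^{2r-2}.$$

Now put $w=w_{r+1}$ and define $\varphi'(a_i)=wy_iw^{-1}$. Then $\|\varphi'\|_1\le30rn$, while
$$|\varphi'^{-1}(a_1)|_a=|w^{-1}y_1w|_y\ge2n^{2r-1}.$$
Thus $\alpha_r(30rn)\ge2n^{2r-1}$. Both functions are nondecreasing, so the lower bounds follow. ∎
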